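\documentclass{article}
\usepackage[a4paper,margin=2.4cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newcommand\Z{\mathbb{Z}}
\newcommand\E{\mathbb{E}}
\newcommand\Pb{\mathbb{P}}
\newcommand\Kb{\mathbb{K}}
\newcommand\e{\mathrm{e}}
\newcommand\F{\mathcal{F}}
\newcommand\Fb{\overline{\mathcal{F}}}
\newcommand\G{\mathcal{G}}
\newcommand\U{\mathcal{U}}
\newcommand\Ed{\mathcal{E}}
\newcommand\Nc{\mathcal{N}}
\newcommand\pib{\overline{\pi}}
\newcommand\rk{\operatorname{rk}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\newtheorem{prop}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}

\begin{document}

\title{A critical dimension for the long time stability\\ of Feynman--Kac flows on infinite lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
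\maketitle

\begin{abstract}
When the weight of a Feynman--Kac flow is a product over the sites of an infinite lattice, minorization arguments no longer give stability. We study this situation for the nonlinear filter of a probabilistic cellular automaton on $\Z^d$ observed through noise. Rebeschini and van Handel showed that such a filter may remember its initial condition forever when the observations have a symmetry, and conjectured that it is stable otherwise. We prove their conjecture for translation invariant models in dimensions $d\leq 2$, at every noise level and for interactions of any strength. We also show that the dimension two is critical. For every $d\geq 3$ there is a model in the same class whose signal mixes in two steps and whose filter is unstable, although such a failure is confined to countably many noise levels. In dimension one we obtain a polynomial rate which depends neither on the dynamics nor on the volume.
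\end{abstract}

\noindent\textbf{Key words}: Feynman--Kac flows; filter stability; probabilistic cellular automata; Imry--Ma argument.

\section{Introduction}

A Feynman--Kac flow moves a probability measure with a Markov kernel, multiplies it by a weight and renormalizes it. Such flows describe nonlinear filters, processes conditioned to survive, and the tilted dynamics of large deviations theory. In each case one first asks whether the initial condition is forgotten. For a fixed number of degrees of freedom, this is well understood. Del Moral and Guionnet~\cite{DMG} proved it under a global mixing condition. Ferr\'e, Rousset and Stoltz~\cite{FRS} treated unbounded spaces under a Lyapunov condition and a local minorization; see also~\cite{CV,BCGM} and, for filters,~\cite{vH}.

Infinite dimensional systems are left open in~\cite{FRS}. There are results for dissipative stochastic partial differential equations~\cite{TvH,NPX}, where the weight is still a regular function of the state. Spatially extended systems are of a different nature, because the logarithm of the weight is a sum over the sites. The minorization constant is then exponentially small in the volume, and in infinite volume the weight is not even defined. For filters of such systems, stability is known when the interactions are weak~\cite{RvHloc}.

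It does not hold in general. Rebeschini and van Handel~\cite{RvH} found a model on $\Z$ whose signal is as ergodic as possible and whose filter is unstable at low noise. The cause is a broken symmetry: the observations do not distinguish a configuration from its opposite. They conjectured that there is no other mechanism. In the form of~\cite[Conjecture~4.1]{RvH}, if each spin of a stable signal on $\{-1,1\}^{\Z}$ is observed with an independent sign error, then the filter is stable for every error probability. For translation invariant models they proved the analogue in continuous time. In discrete time they obtained a weaker statement, in which the last row is observed only on a half-line. They also made a parallel conjecture for hidden Markov random fields, and proved it for monotone fields. To our knowledge both conjectures have remained open, even for translation invariant models.

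This paper settles the translation invariant case, and shows that the answer depends on the dimension. We first describe the results informally. The signal $(X_k)$ is a Markov chain on $E^{\Z^d}$, with $E$ finite, in which each site is updated at random according to its neighbors. Each $X_k^v$ goes through a noisy channel $g$, which produces an observation $Y_k^v$. For a finite set $\Lambda\subset\Z^d$, the associated flow is
\begin{equation}\label{eq:FK}
\Phi_k^\Lambda(\mu)(\varphi)=\frac{\E_\mu\big[\varphi(X_k)\,\e^{\sum_{i=1}^k f_i(X_i)}\big]}{\E_\mu\big[\e^{\sum_{i=1}^k f_i(X_i)}\big]},
\qquad f_i(x)=\sum_{v\in\Lambda}\log g(x^v,Y_i^v),
\end{equation}
where the observations are held fixed in the expectations. We let $\Lambda$ increase to $\Z^d$, and compare the flow started from the law of $X_0$ with the flow started from $\delta_{X_0}$. For translation invariant models whose channel hides no symmetry, we prove the following.
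\begin{itemize}
\item If $d\leq 2$, the two flows merge as $k\to+\infty$, whatever the noise level and the dynamics (Theorem~\ref{th:low}). The conjecture on random fields holds too (Proposition~\ref{prop:field}).
\item If $d\geq 3$, they merge for all noise levels outside a countable set (Theorem~\ref{th:generic}), and exceptional levels do occur (Theorem~\ref{th:counter}).
\item If $d=1$ and the channel is positive, their mean square distance is at most $C\sqrt{(\log k)/k}$, where $C$ depends only on the channel and on the range of the interaction (Theorem~\ref{th:rate}).
\end{itemize}

The proof replaces the minorization of the dynamics by a comparison between a surface and a fluctuation. The remote past reaches a box of side $L$ only through its boundary. It therefore carries an information of order at most $L^{d-1}$ on the observations made in the box at a given time. If it had any local influence, the fluctuations of the noise at that time would move the corresponding log-likelihood ratio by arbitrary multiples of $L^{d/2}$. For $d\leq 2$ this would make the ratio very negative with positive probability, which is impossible.

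This comparison is the argument of Imry and Ma~\cite{IM}, made rigorous for random Gibbs states by Aizenman and Wehr~\cite{AW}. What is new here is that it applies to a single time slice of a filter, so that time does not count as a dimension. The use of entropy to control predictions comes from~\cite{COC,RvH}. The result for generic noise levels follows the area argument of coding theory~\cite{MMU}, used for static estimation on amenable graphs in~\cite{EAM}. The counterexample is a self-dual linear code, which we analyze by adapting the Peierls argument of Ding and Zhuang~\cite{DZ} for the random field Ising model.

Section~\ref{sec:results} contains the main results, first in dimensions one and two and then in higher dimension. Section~\ref{sec:appli} gives applications, including estimates uniform in the volume and an example without translation invariance. Section~\ref{sec:discussion} lists what remains open. The lemmas are proved in the appendices.

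\section{Results}\label{sec:results}

\subsection{Framework}

Let $E$ and $F$ be finite sets and $r\geq 1$ an integer. Distances on $\Z^d$ are measured in the supremum norm, and $x^\Lambda$ is the restriction of a configuration $x$ to $\Lambda$. We set
\[
\partial\Lambda=\{v\notin\Lambda:\ \operatorname{dist}(v,\Lambda)\leq 2r\}.
\]
We write $H(\cdot\,|\,\cdot)$ for the conditional Shannon entropy and $D(\cdot\,\|\,\cdot)$ for the relative entropy. The Euclidean norm of a vector, such as a probability on a finite set, is $\|\cdot\|$.

The signal is a probabilistic cellular automaton on $E^{\Z^d}$. Given the past, the variables $X_k^v$, $v\in\Z^d$, are independent with laws $P^v(X_{k-1},\cdot)$, and $P^v(x,\cdot)$ depends only on the coordinates of $x$ within distance $r$ of $v$. Given the whole signal, the observations $Y_k^v\in F$ are independent with laws $g(X_k^v,\cdot)$, where the channel $g$ is a Markov kernel from $E$ to $F$. If the signal in $\Lambda$ has law $\mu$, the observations in $\Lambda$ have law $\mu g^{\otimes\Lambda}$.

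By Bayes' formula and martingale convergence, the flow~\eqref{eq:FK} started from the law of $X_0$, respectively from $\delta_{X_0}$, converges as $\Lambda\uparrow\Z^d$ to
\[
\pi_k=\Pb(X_k\in\cdot\,|\,Y_1,\dots,Y_k),\qquad \pib_k=\Pb(X_k\in\cdot\,|\,X_0,Y_1,\dots,Y_k).
\]
Their marginals on a finite set $A$ are denoted by $\pi_k^A$ and $\pib_k^A$. We use the notion of stability of~\cite{RvH}.

\begin{definition}
The filter is stable if $\E\|\pib_k^A-\pi_k^A\|\to 0$ as $k\to+\infty$, for every finite $A\subset\Z^d$.
\end{definition}

\subsection{Results in dimensions one and two}

We make three assumptions. Only the first one concerns the signal.

\begin{assumption}[Invariance]\label{as:inv}
The kernels $P^v$ are translates of each other, and the law $\lambda$ of $X_0$ is invariant under the dynamics and under the translations of $\Z^d$.
\end{assumption}

Such a law $\lambda$ always exists. It need not be unique or ergodic. Under Assumption~\ref{as:inv} we extend $(X_k,Y_k)$ to a stationary process indexed by $k\in\Z$.

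\begin{assumption}[Minorization at one site]\label{as:mino}
There exist $\alpha>0$ and a probability $\eta$ on $F$ such that $g(x,\cdot)\geq\alpha\eta$ for all $x\in E$.
\end{assumption}

This holds if $g$ is positive, and also if observations are erased with positive probability. The last assumption says that the channel hides no symmetry: distinct laws of $X_k^v$ give distinct laws of $Y_k^v$.

\begin{assumption}[Observability]\label{as:obs}
The vectors $g(x,\cdot)$, $x\in E$, are linearly independent.
\end{assumption}

The first step is to bound the information that enters a finite set $\Lambda$. Let $\G_k=\sigma(Y_1^\Lambda,\dots,Y_{k-1}^\Lambda)$. Let $\U_k$ be generated by the signal and the observations at all times $i\leq 0$, and outside $\Lambda$ at all times $i\leq k$. We set
\[
I_k(\Lambda)=H(Y_k^\Lambda\,|\,\G_k)-H(Y_k^\Lambda\,|\,\G_k\vee\U_k).
\]
The following lemma, proved in Appendix~\ref{app:surface}, needs none of the assumptions.

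\begin{lemma}\label{lem:surface}
For all $n\geq 1$,
\[
\sum_{k=1}^n I_k(\Lambda)\leq\big(|\Lambda|+(n+1)|\partial\Lambda|\big)\log|E|.
\]
\end{lemma}

We next pass to the stationary regime. We compare two observers who have seen everything up to time $0$ except $Y_0^\Lambda$. The second one also knows the remote past of the signal:
\[
\F_\Lambda=\sigma\big((Y_i)_{i<0},\,Y_0^{\Lambda^c}\big),\qquad
\Fb_\Lambda=\bigcap_{k\geq 1}\Big(\F_\Lambda\vee\sigma\big((X_i)_{i\leq -k}\big)\Big).
\]
Their predictions, and the log-likelihood ratio between them, are
\[
q_\Lambda=\Pb(Y_0^\Lambda\in\cdot\,|\,\F_\Lambda),\qquad p_\Lambda=\Pb(Y_0^\Lambda\in\cdot\,|\,\Fb_\Lambda),\qquad
\ell_\Lambda=\log\frac{p_\Lambda}{q_\Lambda}(Y_0^\Lambda).
\]
We write $p_v,q_v$ when $\Lambda=\{v\}$. We shall perturb the noise at time $0$ by means of the variables
\[
G_v=\sum_{y:\,\eta(y)>0}\eta(y)\log\frac{p_v}{q_v}(y)-\log\frac{p_v}{q_v}(Y_0^v),\qquad
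\xi_v=\frac{\eta(Y_0^v)}{g(X_0^v,Y_0^v)}-1,\qquad
Z_\delta=\prod_{v\in\Lambda}(1+\delta\xi_v).
\]
For $\delta\in[0,1]$, the probability $Z_\delta\Pb$ is the law of the model in which each $Y_0^v$, $v\in\Lambda$, is redrawn from $\eta$ with probability $\delta$. The next lemma is proved in Appendix~\ref{app:ratio}.

\begin{lemma}\label{lem:ratio}
Let Assumptions~\ref{as:inv} and~\ref{as:mino} hold, in any dimension.
\begin{enumerate}
\item[(i)] We have $\E[\ell_\Lambda]\leq|\partial\Lambda|\log|E|$ and $\E[\e^{-\ell_\Lambda}]\leq 1$.
\item[(ii)] The field $(G_v)$ is stationary and square integrable, $\E[G_0]\leq-\E[D(p_0\|q_0)]$, and
\begin{equation}\label{eq:deriv}
(1-\delta)\frac{d}{d\delta}\E[Z_\delta\ell_\Lambda]=\E\Big[Z_\delta\sum_{v\in\Lambda}G_v\Big].
\end{equation}
\item[(iii)] If $p_0=q_0$ almost surely, then $p_\Lambda=q_\Lambda$ almost surely for every finite $\Lambda$. If Assumption~\ref{as:obs} also holds, the filter is stable.
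\end{enumerate}
\end{lemma}

We can now prove the main result.

\begin{theorem}\label{th:low}
Let $d\leq 2$. Under Assumptions~\ref{as:inv}, \ref{as:mino} and~\ref{as:obs}, the filter is stable.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:ratio} it suffices to show that $\gamma=-\E[G_0]\geq 0$ vanishes. Let $\Lambda$ be a cube with $N$ sites. Since $d\leq 2$, there is a constant $C_0$ such that
\begin{equation}\label{eq:dim}
\E[\ell_\Lambda]\leq|\partial\Lambda|\log|E|\leq C_0\sqrt N .
\end{equation}
Fix $a>0$, take $N\geq 4a^2$, and let $0\leq\delta\leq a/\sqrt N$.

\textbf{Step 1: the perturbed ratio is bounded below.}
Given all the variables except $Y_0^\Lambda$, the $\xi_v$ are independent and centered, with variance at most $1/\alpha$. Hence
\[
\E[Z_\delta^2]\leq(1+\delta^2/\alpha)^N\leq c_a^2,\qquad c_a=\e^{a^2/(2\alpha)}.
\]
By Lemma~\ref{lem:ratio}(i), $\Pb(\ell_\Lambda<-t)\leq\e^{-t}$, so the negative part of $\ell_\Lambda$ has second moment at most $2$. The Cauchy--Schwarz inequality gives
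\begin{equation}\label{eq:lower}
\E[Z_\delta\ell_\Lambda]\geq-\sqrt2\,c_a .
\end{equation}

\textbf{Step 2: its slope is not affected by the perturbation.}
By the mean ergodic theorem, $N^{-1}\sum_{v\in\Lambda}G_v$ converges in $L^2$ to a translation invariant variable $\overline G$ with mean $-\gamma$. Let $\varepsilon_N$ be the $L^2$ distance to the limit. Approximating $\overline G$ by local functions and translating them far away, we see that $\overline G$ is almost surely a function of the variables outside $\Lambda$. Therefore $\E[Z_\delta\overline G]=-\gamma$, and
\[
\E\Big[Z_\delta\sum_{v\in\Lambda}G_v\Big]\leq N(-\gamma+c_a\varepsilon_N).
\]
Since $\delta\leq 1/2$, it follows from~\eqref{eq:deriv} that $\frac{d}{d\delta}\E[Z_\delta\ell_\Lambda]\leq N(-\gamma+2c_a\varepsilon_N)$.

\textbf{Step 3: conclusion.}
We integrate from $0$ to $a/\sqrt N$ and use~\eqref{eq:dim} and~\eqref{eq:lower}:
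\[
-\sqrt2\,c_a\leq C_0\sqrt N+a\sqrt N\,(-\gamma+2c_a\varepsilon_N).
\]
Dividing by $\sqrt N$ and letting $N\to+\infty$ gives $a\gamma\leq C_0$. As $a$ is arbitrary, $\gamma=0$.
\end{proof}

\begin{remark}
Assumption~\ref{as:obs} is used only in the last assertion of Lemma~\ref{lem:ratio}. Without it we still have $p_\Lambda=q_\Lambda$. In dimensions one and two, the remote past can thus be remembered only through features of the signal which do not affect the law of the current observations.

Stability also implies that priors with a density are forgotten. If $\pi_k^\mu$ is the filter for the initial law $\mu=\theta\lambda$, and $\varphi$ is a local function, Bayes' formula gives
\[
\E_\mu|\pi_k^\mu(\varphi)-\pi_k(\varphi)|\leq\E\big[\theta(X_0)\,|\pib_k(\varphi)-\pi_k(\varphi)|\big]\xrightarrow[k\to+\infty]{}0.
\]
\end{remark}

\subsection{Results in higher dimension}

For $d\geq 3$ the surface term dominates the fluctuation. It is still negligible compared with the volume, and this suffices if the noise level is allowed to vary. For a probability $\eta$ on $F$ we set
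\[
g_t(x,\cdot)=t\,g(x,\cdot)+(1-t)\,\eta,\qquad 0<t<1 .
\]
Symmetric channels and erasure channels are families of this form. Each $g_t$ satisfies Assumption~\ref{as:mino}, and it satisfies Assumption~\ref{as:obs} if $g$ does.

We need a finite dimensional estimate. Let $\mu,\nu$ be two laws on $E^\Lambda$, with $|\Lambda|=N\geq 2$. Let $\mu_v$ and $\nu_v$ be the conditional laws of the signal at $v$ given the observations at the other sites, computed with the priors $\mu$ and $\nu$. Set
\[
J(\mu,\nu;g)=\sum_{v\in\Lambda}\int\|\mu_v-\nu_v\|^2\,d(\mu g^{\otimes\Lambda}).
\]
The first part of the next lemma is a discrete version of an identity of Verd\'u~\cite{Verdu}. The second part is used in Section~\ref{sec:volume}. Both are proved in Appendix~\ref{app:J}.

\begin{lemma}\label{lem:J}
Let $g$ satisfy Assumption~\ref{as:obs}. There is a constant $C$, depending only on $g$, such that:
\begin{enumerate}
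\item[(i)] if $\mu\ll\nu$ and $0<s<1$, then $\displaystyle\int_0^s t\,J(\mu,\nu;g_t)\,dt\leq C\,D(\mu g_s^{\otimes\Lambda}\|\nu g_s^{\otimes\Lambda})$;
\item[(ii)] if $g$ is positive, then $J(\mu,\nu;g)\leq C\sqrt{N\log N}\,\big(1+D(\mu g^{\otimes\Lambda}\|\nu g^{\otimes\Lambda})\big)$.
\end{enumerate}
\end{lemma}

\begin{theorem}\label{th:generic}
Let $d\geq 1$, and let Assumptions~\ref{as:inv} and~\ref{as:obs} hold. Then the filter for the channel $g_s$ is stable for all $s\in(0,1)$ outside a countable set.
\end{theorem}

\begin{proof}
Observe the signal through $g_s$ at times $1,\dots,k-1$, and through $g_t$ at time $k$ at all sites except the origin. Let $u_k(s,t)$ be the expected squared norm of the conditional law of $X_k^0$ given these observations. Let $\bar u_k(s,t)$ be the same quantity when $X_0$ is also given. By orthogonality of martingale increments, $\bar u_k-u_k$ is the expected squared distance between the two conditional laws.

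By stationarity and the Markov property, $u_k$ increases and $\bar u_k$ decreases with $k$, to limits $u\leq\bar u$. These limits are nondecreasing in $s$ and in $t$, because a lower level can be simulated from a higher one by redrawing observations from $\eta$.

We apply Lemma~\ref{lem:J}(i) to the conditional laws $\mu$ and $\nu$ of $X_k^\Lambda$ given $\G_k\vee\U_k$ and given $\G_k$, for the channel $g_s$. The two $\sigma$-fields defining $u_k$ and $\bar u_k$, translated by $v\in\Lambda$, lie between those defining $\nu_v$ and $\mu_v$. Hence
\[
|\Lambda|\int_0^s t\,(\bar u-u)(s,t)\,dt\leq C\,I_k(\Lambda).
\]
We average over $k$, use Lemma~\ref{lem:surface}, and take larger and larger cubes. This shows that $\bar u(s,t)=u(s,t)$ for almost every $t<s$. Given $s'<s$, choose such a $t$ in $(s',s)$. Then
\[
\bar u(s',s')\leq\bar u(s,t)=u(s,t)\leq u(s,s)\leq\bar u(s,s).
\]
Thus $u(s,s)=\bar u(s,s)$ at every continuity point of the monotone function $s\mapsto\bar u(s,s)$. At such a point $X_0^0$ has the same conditional law given $\F_{\{0\}}$ and given $\Fb_{\{0\}}$. So $p_0=q_0$, and Lemma~\ref{lem:ratio}(iii) applies.
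\end{proof}

The exceptional levels are first order transitions, at which any amount of additional information changes the posterior macroscopically. We now construct one, starting from a random linear system.

Let $K\geq 1$ be an integer and $\Kb$ a finite field. An \emph{index} is a pair formed by an edge of $\Z^d$ and an element of $\{1,\dots,K\}$. Two indices are \emph{adjacent} if their edges have an endpoint in common, which includes the case of equal edges. Set $\rho=3/14$ and let $c\in(0,1)$. Each index is declared a row with probability $\rho$ and a column with probability $c$, all these choices being independent. The matrix $M$ has independent entries, uniform in $\Kb$ when the row and the column are adjacent, and zero otherwise.

A column $j$ is \emph{determined} if the unit vector $e_j$ is a finite linear combination of rows of $M$. Let $\phi(c)$ be the probability that $j$ is determined, given that it is a column. By symmetry it does not depend on $j$. The following lemma is proved in Appendix~\ref{app:code}.

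\begin{lemma}\label{lem:code}
Let $d\geq 3$. There exist $K$ and $\Kb$ such that $\phi(c)\geq 9/10$ for $c<\rho$, and $\phi(c)\leq 1/10$ for $c\geq\rho$.
\end{lemma}

\begin{theorem}\label{th:counter}
For every $d\geq 3$ there is a model with range $r=1$ which satisfies Assumptions~\ref{as:inv}, \ref{as:mino} and~\ref{as:obs}, in which $X_k$ is independent of $X_0$ for all $k\geq 2$, and whose filter is not stable.
\end{theorem}

\begin{proof}
\textbf{Step 1: the model.}
Take $K$ and $\Kb$ from Lemma~\ref{lem:code}. Each index is stored at the lexicographically smaller endpoint of its edge. At time $k$, the index $i$ carries five components:
\begin{itemize}
\item two new uniform elements $U_k^i$ and $W_k^i$ of $\Kb$;
\item the copy $V_k^i=U_{k-1}^i$;
\item a link $\Theta_k^i$, equal to $(0,\,W_k^i-W_{k-1}^i)$ or to $(1,\,U_k^i-W_{k-1}^i)$ according to a new fair coin;
\item an equation $\Pi_k^i=\big((a^{ij}_k)_j,\ \sum_j a_k^{ij}U_{k-1}^j\big)$, where $j$ runs over the indices adjacent to $i$ and the $a_k^{ij}$ are new uniform elements of $\Kb$.
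\end{itemize}
All the new variables are independent. This is a translation invariant automaton of range $1$. Since $X_k$ is a function of the variables drawn at times $k$ and $k-1$, it is independent of $X_0$ for $k\geq 2$, and its law $\lambda$ satisfies Assumption~\ref{as:inv}.

Each component is either revealed or erased, independently of everything else. The equations are revealed with probability $\rho$, and the other components with probability $1/2$. The channel is a tensor product of erasure channels, so Assumption~\ref{as:obs} holds. Assumption~\ref{as:mino} holds with $\eta$ the point mass at the totally erased symbol.

\textbf{Step 2: reduction to the linear system.}
Condition on the erasures, and on the coins and coefficients that are revealed. The observations are then linear functions of the independent uniform variables $U_t^i,W_t^i$. The revealed links join these variables into disjoint paths. Each path contains at most one variable $U_t^i$, located at its end, because $W_{t-1}^i$ is linked forward to at most one of $W_t^i$ and $U_t^i$. The variables $(U_{k-1}^i)_i$ and their paths therefore form a subsystem which is independent of all the others.

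Let $z_t$ be the probability that $W_t^i$ is revealed or is linked backward to a known variable. Then
\[
z_t=\tfrac12+\tfrac18z_{t-1},
\]
with $z_0=0$ for $\pi_k$ and $z_0=1$ for $\pib_k$. The fixed point is $4/7$, so for all $t$ we have $z_t<4/7$ in the first case and $z_t>4/7$ in the second.

Let $k\geq 2$. Before the equations are used, $U_{k-1}^i$ is unknown when $U_{k-1}^i$ and $V_k^i$ are erased and its path contains no known variable. These events are independent over $i$ and have probability $\frac14(1-z_{k-2}/4)$. This equals $\rho$ when $z_{k-2}=4/7$. It is thus a number $c_k>\rho$ for $\pi_k$, and a number $\bar c_k<\rho$ for $\pib_k$.

The unknown variables are independent and uniform, and the revealed equations $\Pi_k^i$ give their image under a matrix distributed as $M$. A determined column is known exactly. Any other column is independent of every finite set of equations, hence of all of them, and it remains uniform.

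\textbf{Step 3: conclusion.}
Fix an index $j$. The law of $V_k^j$ under each filter is either a point mass or uniform. Under $\pi_k$ it is uniform with probability $c_k(1-\phi(c_k))\geq 9\rho/10$. Under $\pib_k$ it is uniform with probability $\bar c_k(1-\phi(\bar c_k))\leq\rho/10$. So, for every $k\geq 2$, with probability at least $4\rho/5$ one marginal is uniform and the other is a point mass.
\end{proof}

\section{Applications}\label{sec:appli}

\subsection{Spins observed with sign errors, and hidden random fields}

Let $E=F=\{-1,1\}$, and let each observation have the wrong sign with probability $p\in(0,1/2)$. Assumptions~\ref{as:mino} and~\ref{as:obs} hold. For $d=1$, Theorem~\ref{th:low} is then~\cite[Conjecture~4.1]{RvH} for translation invariant models. The stability of the signal, which is assumed in the conjecture, is not needed. The theorem applies for instance to any translation invariant stationary law of Toom's automaton on $\Z^2$. The static conjecture of~\cite[Section~5]{RvH} is obtained in the same way.

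\begin{prop}\label{prop:field}
Let $X$ be a translation invariant Markov random field of finite range on $E^{\Z^d}$, with $d\leq 2$. Let $Y$ be its observation through a channel satisfying Assumptions~\ref{as:mino} and~\ref{as:obs}. Then, for every finite $A$,
\[
\E\big\|\Pb(X^A\in\cdot\,|\,Y,X^{B^c})-\Pb(X^A\in\cdot\,|\,Y)\big\|\longrightarrow 0\qquad\text{as the finite set } B \text{ increases to }\Z^d .
\]
\end{prop}

\begin{proof}
Set $\F_\Lambda=\sigma(Y^{\Lambda^c})$ and $\Fb_\Lambda=\bigcap_B\sigma(Y^{\Lambda^c},X^{B^c})$. Take $r$ at least equal to the range of the field. The Markov property gives
\[
\E[\ell_\Lambda]\leq H(Y^\Lambda)-H(Y^\Lambda\,|\,X^{\partial\Lambda})\leq|\partial\Lambda|\log|E|.
\]
Apart from this bound, the proofs of Lemma~\ref{lem:ratio} and Theorem~\ref{th:low} do not use the time variable. They show that $X^A$ has the same conditional law given $\Fb_\emptyset$ and given $\F_\emptyset$. The claim follows by backward martingale convergence.
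\end{proof}

\subsection{Convergence results uniform with respect to the volume}\label{sec:volume}

In dimension one there is room between the surface and the fluctuation, and the argument becomes quantitative. It then needs neither translation invariance nor stationarity.

It also covers flows which can be computed. Let $\Lambda$ be an interval, and freeze the signal outside $\Lambda$ in an arbitrary configuration. This gives a Markov chain on $E^\Lambda$. We denote by $\widehat\pi_k$ the flow~\eqref{eq:FK} for this chain, started from an arbitrary law and driven by the true observations.

\begin{theorem}\label{th:rate}
Let $d=1$, and let $g$ be positive and satisfy Assumption~\ref{as:obs}. The kernels $P^v$ and the law of $X_0$ are arbitrary. There is a constant $C$, depending only on $g$ and $r$, such that for every interval $\Lambda$ of length $L\geq 2$ and every $n\geq 1$,
\begin{equation}\label{eq:rate}
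\frac1{nL}\sum_{k=1}^n\sum_{v\in\Lambda}\E\|\pib_k^v-\pi_k^v\|^2\leq C\sqrt{\frac{\log L}{L}}\,\Big(1+\frac Ln\Big).
\end{equation}
If Assumption~\ref{as:inv} holds, then $\E\|\pib_k^0-\pi_k^0\|^2\leq 2C\sqrt{(\log k)/k}$ for all $k\geq 2$.

If all the transition probabilities $P^v(x,x')$ are at least $\beta>0$, then~\eqref{eq:rate} also holds with $\widehat\pi_k$ in place of $\pib_k$, with a constant depending in addition on $\beta$.
\end{theorem}

The last assertion says that the flow on a window forgets its initial and boundary conditions, on average, within a time of order $L$. A minorization of the chain on $E^\Lambda$ only gives a time exponential in $L$. The localization error found in~\cite{RvHloc} is much smaller than the one above, but it requires weak interactions.

\begin{proof}
Let $\mu$ and $\nu$ be the conditional laws of $X_k^\Lambda$ given $\G_k\vee\U_k$ and given $\G_k$. Let $\mu_v'$ and $\nu_v'$ be the marginals at $v$ obtained after conditioning further on $Y_k^\Lambda$. They are deduced from $\mu_v$ and $\nu_v$ by Bayes' formula at the single site $v$, which is a Lipschitz map because $g$ is positive. By Lemma~\ref{lem:J}(ii),
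\begin{equation}\label{eq:window}
\sum_{v\in\Lambda}\E\|\mu_v'-\nu_v'\|^2\leq C\sqrt{L\log L}\,\big(1+I_k(\Lambda)\big).
\end{equation}
The $\sigma$-fields defining $\nu_v'$, $\pi_k^v$, $\pib_k^v$ and $\mu'_v$ increase in this order. So~\eqref{eq:window} holds for any two of these four laws. Lemma~\ref{lem:surface} and $|\partial\Lambda|=4r$ give~\eqref{eq:rate}. Under Assumption~\ref{as:inv}, the summand in~\eqref{eq:rate} does not depend on $v$ and is nonincreasing in $k$, and we take $L=n$.

For the last assertion, we replace $\nu$ by the prediction of $X_k^\Lambda$ made by the frozen chain. Then~\eqref{eq:window} bounds the distance between $\mu'_v$ and $\widehat\pi_k^v$, provided that we add to $I_k(\Lambda)$ the expected relative entropy between the true and the frozen predictions of $Y_k^\Lambda$ given $\G_k$. By the chain rule, the sum of these terms over $k\leq n$ is the relative entropy between the two laws of $(Y_1^\Lambda,\dots,Y_n^\Lambda)$. It is at most the relative entropy between the two laws of $(X_1^\Lambda,\dots,X_n^\Lambda)$.

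For a trajectory $(x_1,\dots,x_n)$ in $E^\Lambda$, consider the product of the factors $P^v(x_{k-1},x_k^v)$ over $2\leq k\leq n$ and over the sites $v$ at distance more than $r$ from $\Lambda^c$. The true probability of the trajectory is at most this product. Its probability for the frozen chain is at least $\beta^{L+2rn}$ times this product. The relative entropy is therefore at most $(L+2rn)\log(1/\beta)$, and the triangle inequality concludes the proof.
\end{proof}

\subsection{A model without translation invariance}

Without Assumption~\ref{as:inv}, information may travel from infinity to a given site without being seen on its way.

\begin{prop}\label{prop:wedge}
There is a stationary automaton on $\Z^2$, with three bits per site, such that each finite window of $X_k$ is independent of $X_0$ for large $k$, and whose filter is unstable when each bit is observed with a suitable error probability $p\in(0,1/2)$.
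\end{prop}

\begin{proof}
The bits $S,R,B$ vanish outside the wedge $\{(n,j):0\leq j\leq n\}$, and sums are taken modulo $2$. The bits $R_k^{n,j}$ with $1\leq j\leq n$ are new and uniform at each step, and $R_k^{n,0}=0$. The bit $B_k^{n,0}$ is new and uniform if $n\geq n_0$, and is zero otherwise. In the wedge we set $B_k^{n,j}=B_{k-1}^{n,j-1}$ for $j\geq 1$, and
\[
S_k^{n,j}=S_{k-1}^{n+1,j}+\mathbf 1_{\{j=n\}}S_{k-1}^{n+1,n+1}+R_{k-1}^{n,j}+R_{k-1}^{n,j+1}+\mathbf 1_{\{j=0\}}B_{k-1}^{n,0}.
\]
The uniform law on the bits which are not identically zero is stationary. The column sums $\Sigma_k^n=\sum_jS_k^{n,j}$ satisfy $\Sigma_k^n=\Sigma_{k-1}^{n+1}+B_{k-1}^{n,0}$.

Fix a finite window and let $k$ be large. The sums $\Sigma_k^n$ of the columns meeting the window contain distinct new bits $B$ from a column beyond it, and the bits $R_{k-1}$ make each column uniform given its sum. So the window is independent of $X_0$.

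We now compare the two ways of guessing the bit
\[
S_k^{0,0}=\Sigma_0^k+\sum_{n<k}B_{k-1-n}^{n,0}.
\]
Represent the channel as replacing each bit by a uniform one with probability $2p$. Consider the planar graph whose vertices are the equations defining $S_{k-n}^{n,j}$, for $n<k$. Its edges are the bits $S$ and $R$ occurring in these equations. Suppose that a path of replaced bits joins $S_k^{0,0}$ to one of the bits $S_0^{k,j}$. Flipping all the bits of this path preserves the equations, the law of the signal and the observations, so $S_k^{0,0}$ is conditionally uniform.

If there is no such path, a dual path of bits that were not replaced crosses the wedge. There are at most $C^m$ dual crossings of length $m$. This event has therefore probability at most $1/10$ when $p$ is close enough to $1/2$. Any guess based on $Y_1,\dots,Y_k$ is then correct with probability at most $0.55$.

On the other hand, each $B_{k-1-n}^{n,0}$ is either part of $X_0$ or is observed $n+1$ times by time $k$. Majority votes recover all these bits with probability at least $0.9$ if $n_0$ is large. With the knowledge of $X_0$, the bit $S_k^{0,0}$ can thus be guessed with probability at least $0.9$, for every $k$.
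\end{proof}

\section{Discussion}\label{sec:discussion}

In the theory of~\cite{FRS}, a Feynman--Kac flow is stable because its kernel mixes. For filters on an infinite lattice, this is neither necessary nor sufficient. Theorem~\ref{th:low} holds for signals that do not mix at all, and Theorem~\ref{th:counter} concerns a signal that mixes in two steps. Stability comes from the randomness of the weights, and the dimension decides whether this randomness is strong enough. For the same reason, our method says nothing about the deterministic extensive weights of large deviations theory.

Three questions remain open. First, the conjecture of~\cite{RvH} also makes sense for inhomogeneous models on $\Z$. For these, Theorem~\ref{th:rate} gives stability only on average over the sites, and Proposition~\ref{prop:wedge} shows that the pointwise statement is false on $\Z^2$. Second, the channel in Theorem~\ref{th:counter} has erasures, because an exact duality is used to locate the transition. We expect the same phenomenon for positive channels, but we have not proved it. Third, our proof gives no rate in dimension two, and we do not know the optimal rate in dimension one.

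\appendix

\section{Useful theorems}\label{app:tools}

We use the bounded differences inequality~\cite{McD}. If a function $\Psi$ of $m$ independent variables changes by at most $b$ when one of them is modified, then $\Pb(|\Psi-\E\Psi|>t)\leq2\exp(-2t^2/(mb^2))$.

For a finite set $A\subset\Z^d$, let $\partial_eA$ be the set of edges with exactly one endpoint in $A$. Let $\mathcal A_n$ be the family of finite connected sets which contain the origin, have a connected complement, and satisfy $|\partial_eA|=n$. It is classical that $|\mathcal A_n|\leq C^n$, where $C$ depends only on $d$.

\begin{theorem}[\cite{FFS,DZ}]\label{th:FFS}
Let $d\geq 3$ and $\varepsilon>0$. There exists $\sigma>0$ with the following property. Let $(\Delta_A)$ be random variables indexed by the finite subsets of $\Z^d$, such that $\Delta_\emptyset=0$ and, for all $A\neq A'$ and $t>0$,
\[
\Pb(|\Delta_A-\Delta_{A'}|>t)\leq2\exp\Big(-\frac{t^2}{\sigma^2|A\triangle A'|}\Big).
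\]
Then, with probability at least $1-\varepsilon$, we have $|\Delta_A|<n$ for all $n$ and all $A\in\mathcal A_n$.
\end{theorem}

Fisher, Fr\"ohlich and Spencer~\cite{FFS} prove this for sums of independent variables, and Ding and Zhuang~\cite{DZ} observe that only the tail bound is used. Indeed, for $A\in\mathcal A_n$, let $A_l$ be the union of the dyadic cubes of side $2^l$ that are at least half covered by $A$. It is shown in~\cite{FFS} that $|A_l\triangle A_{l+1}|\leq C2^ln$, and that $A_l$ takes at most $\exp(C(l+1)n2^{-(d-1)l})$ values. Moreover $A_l$ is empty when $2^{(d-1)l}>Cn$. The theorem follows by a union bound over the events $|\Delta_{A_l}-\Delta_{A_{l+1}}|>n/(2(l+1)^2)$.

\section{Proof of Lemma~\ref{lem:surface}}\label{app:surface}

Set $\Gamma_k=(X_0^\Lambda,X_0^{\partial\Lambda},\dots,X_k^{\partial\Lambda})$. Given $\U_k$, the law of $(X_1^\Lambda,\dots,X_k^\Lambda)$ is proportional to
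\[
\prod_{i=1}^k\ \prod_{\operatorname{dist}(v,\Lambda)\leq r}P^v(X_{i-1},X_i^v),
\]
since the other transition kernels, and the observations contained in $\U_k$, do not involve these coordinates. This law depends on $\U_k$ only through $\Gamma_k$. Hence, for $k\leq n$,
\[
H(Y_k^\Lambda\,|\,\G_k\vee\U_k)=H(Y_k^\Lambda\,|\,\G_k,\Gamma_k)\geq H(Y_k^\Lambda\,|\,\G_k,\Gamma_n).
\]
By the chain rule,
\[
\sum_{k=1}^nI_k(\Lambda)\leq H(Y_1^\Lambda,\dots,Y_n^\Lambda)-H(Y_1^\Lambda,\dots,Y_n^\Lambda\,|\,\Gamma_n)\leq H(\Gamma_n).
\]
Finally, $\Gamma_n$ consists of $|\Lambda|+(n+1)|\partial\Lambda|$ elements of $E$.

\section{Proof of Lemma~\ref{lem:ratio}}\label{app:ratio}

Let $(\mathcal B_k)$ be $\sigma$-fields decreasing to $\mathcal B$, and let $T$ take finitely many values. On $\{T=t\}$ we have
\[
\Pb(\,\cdot\,|\,\mathcal B_k,T)=\Pb(\,\cdot\cap\{T=t\}\,|\,\mathcal B_k)\big/\Pb(T=t\,|\,\mathcal B_k).
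\]
By backward martingale convergence, $\bigcap_k(\mathcal B_k\vee\sigma(T))=\mathcal B\vee\sigma(T)$ up to null sets. Consequently, for $\Lambda'\subset\Lambda$,
\begin{equation}\label{eq:consistent}
\Fb_{\Lambda'}=\Fb_\Lambda\vee\sigma(Y_0^{\Lambda\setminus\Lambda'}),\qquad \F_{\Lambda'}=\F_\Lambda\vee\sigma(Y_0^{\Lambda\setminus\Lambda'}).
\end{equation}
Moreover, if $\mu$ and $\nu$ are the conditional laws of $X_0^\Lambda$ given $\Fb_\Lambda$ and given $\F_\Lambda$, then
\begin{equation}\label{eq:mixture}
p_\Lambda=\mu g^{\otimes\Lambda},\qquad q_\Lambda=\nu g^{\otimes\Lambda}.
\end{equation}

\subsubsection*{Step 1: proof of (i)}
We have $\E[\ell_\Lambda]=H(Y_0^\Lambda|\F_\Lambda)-H(Y_0^\Lambda|\Fb_\Lambda)$. After a time shift by $k$, the inclusions $\G_k\subset\F_\Lambda\subset\Fb_\Lambda\subset\G_k\vee\U_k$ hold. So $\E[\ell_\Lambda]\leq I_k(\Lambda)$ for every $k$, and the first bound follows from Lemma~\ref{lem:surface} by letting $n\to+\infty$. For the second one, $\E[\e^{-\ell_\Lambda}|\Fb_\Lambda]=\sum_{y:\,p_\L(y)>0}q_\Lambda(y)\leq1$, where $p_\L$ stands for $p_\Lambda$.

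\subsubsection*{Step 2: proof of (ii)}
Stationarity follows from Assumption~\ref{as:inv}. By~\eqref{eq:mixture}, $p_v$ and $q_v$ are at least $\alpha\eta$, so the first term of $G_v$ is bounded. The probability that $p_v(Y_0^v)\leq t$ is at most $|F|t$, and the same holds for $q_v$. Hence $G_v$ is square integrable, and so is $\ell_\Lambda$ for the same reason.

Since $\E[p_0(y)|\F_{\{0\}}]=q_0(y)$, Jensen's inequality shows that the first term of $G_0$ has a nonpositive mean. The second term has mean $-\E[D(p_0\|q_0)]$.

Fix $v\in\Lambda$. Let $\E_v$ be the conditional expectation given all the variables except $Y_0^v$. Let $\eta_v$ be the operator which averages $Y_0^v$ with respect to $\eta$. By Assumption~\ref{as:mino}, $\E_v[(1+\xi_v)\psi]=\eta_v\psi$ for any integrable $\psi$. By~\eqref{eq:consistent}, $p_v$ and $q_v$ are the one-site conditional laws of $p_\Lambda$ and $q_\Lambda$. Therefore
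\[
G_v=\eta_v\ell_\Lambda-\ell_\Lambda,\qquad \eta_vG_v=0 .
\]
It follows that
\[
\E_v[\xi_v\ell_\Lambda]=\E_v[G_v],\qquad \E_v[(1+\delta\xi_v)G_v]=(1-\delta)\,\E_v[G_v].
\]
We multiply these identities by $\prod_{w\neq v}(1+\delta\xi_w)$, take expectations and sum over $v$. This gives~\eqref{eq:deriv}.

\subsubsection*{Step 3: proof of (iii)}
If $p_0=q_0$, all the $G_v$ vanish, and by~\eqref{eq:deriv} the polynomial $\delta\mapsto\E[Z_\delta\ell_\Lambda]$ is constant. Using Jensen's inequality as in Step~2,
\[
\E[D(p_\Lambda\|q_\Lambda)]=\E[\ell_\Lambda]=\E[Z_1\ell_\Lambda]=\sum_y\eta^{\otimes\Lambda}(y)\,\E\Big[\log\frac{p_\Lambda}{q_\Lambda}(y)\Big]\leq0 .
\]
So $p_\Lambda=q_\Lambda$. Under Assumption~\ref{as:obs} the rows of $g^{\otimes\Lambda}$ are linearly independent, and~\eqref{eq:mixture} gives $\mu=\nu$. By~\eqref{eq:consistent} and Bayes' formula, $X_0^\Lambda$ then has the same conditional law given $\Fb_\emptyset$ and given $\F_\emptyset$.

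By stationarity and the Markov property, the pair $(\pib_k^\Lambda,\pi_k^\Lambda)$ is distributed as
\[
\Big(\Pb\big(X_0^\Lambda\in\cdot\,\big|\,(X_i)_{i\leq-k},(Y_i)_{i\leq0}\big),\ \Pb\big(X_0^\Lambda\in\cdot\,\big|\,Y_{-k+1},\dots,Y_0\big)\Big).
\]
By martingale convergence, the two components tend to the conditional laws given $\Fb_\emptyset$ and $\F_\emptyset$. The filter is therefore stable.

\section{Proof of Lemma~\ref{lem:J}}\label{app:J}

Consider first a channel $g$ satisfying Assumption~\ref{as:mino}, and assume that $P=\mu g^{\otimes\Lambda}$ is absolutely continuous with respect to $Q=\nu g^{\otimes\Lambda}$. In this appendix, $p_v=\mu_vg$ and $q_v=\nu_vg$ are the one-site conditional laws of $P$ and $Q$. We set
\[
\ell=\log\frac PQ,\qquad s_P(y)=\sum_{v\in\Lambda}\Big(\frac{\eta(y^v)}{p_v(y^v)}-1\Big),\qquad s_Q(y)=\sum_{v\in\Lambda}\Big(\frac{\eta(y^v)}{q_v(y^v)}-1\Big).
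\]
The function $\ell-\log(p_v/q_v)(y^v)$ does not depend on $y^v$. Conditioning the $v$-th terms on the other coordinates, we obtain
\begin{equation}\label{eq:dissip}
\begin{aligned}
P(s_Q)-P(s_P\ell)&=\sum_{v\in\Lambda}P\Big[D(p_v\|q_v)+\sum_{z\in F}\eta(z)\Big(\frac{p_v}{q_v}-1-\log\frac{p_v}{q_v}\Big)(z)\Big]\\
&\geq\frac12\sum_{v\in\Lambda}P\big[\|p_v-q_v\|^2\big].
\end{aligned}
\end{equation}
The inequality uses Pinsker's inequality and $u-1-\log u\geq0$.

To prove (i), we apply this to $g_t$. Since $t\,\partial_tg_t=g_t-\eta$, we have $t\,\partial_tP=-s_PP$ and $t\,\partial_tQ=-s_QQ$. The left hand side of~\eqref{eq:dissip} is thus $t\,\partial_tD(P\|Q)$. Moreover $p_v-q_v=t(\mu_v-\nu_v)g$. By Assumption~\ref{as:obs}, the right hand side is at least $t^2J(\mu,\nu;g_t)/C$. We divide by $t$ and integrate.

To prove (ii), we take $\eta$ uniform and write $D=D(P\|Q)$. Under the joint law of the signal $x$ and the observations $y$, the function $s_P$ is the conditional expectation given $y$ of $\sum_v(\eta(y^v)/g(x^v,y^v)-1)$. Given $x$, the terms of this sum are independent, centered and bounded. By Hoeffding's and Jensen's inequalities,
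\[
P(\e^{\theta s_P})\leq\e^{C\theta^2N},\qquad Q(\e^{\theta s_Q})\leq\e^{C\theta^2N},\qquad\theta\in\mathbb R .
\]
The entropy inequality with $\theta=N^{-1/2}$ gives $P(s_Q)\leq C\sqrt N(1+D)$. Next, $|s_P|\leq C\sqrt{N\log N}$ outside a set of $P$-probability at most $2N^{-2}$, while $|s_P\ell|\leq CN^2$ everywhere. Since $P(\e^{-\ell})\leq1$, we have $P(|\ell|)\leq D+2$. Hence
\[
|P(s_P\ell)|\leq C\sqrt{N\log N}\,(D+2)+C .
\]
Together with~\eqref{eq:dissip} and Assumption~\ref{as:obs}, this proves (ii).

\section{Proof of Lemma~\ref{lem:code}}\label{app:code}

A \emph{codeword} is a finitely supported vector $x$, indexed by the columns, such that $Mx=0$. We say that a vector \emph{touches} a site if it is nonzero on some edge containing that site. The main task is to show that, for $K$ large and then $|\Kb|$ large,
\begin{equation}\label{eq:peierls}
\Pb(\text{some codeword touches the origin})\leq1/100\qquad\text{when } c=\rho .
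\end{equation}
We take $c=\rho$ in Steps 1 to 4. Let $\Ed(A)$ be the set of edges with both endpoints in $A$. It suffices to prove~\eqref{eq:peierls} for the space $\Nc$ of codewords supported in $\Ed(\Lambda)$, where $\Lambda$ is an arbitrary cube containing the origin.

\subsubsection*{Step 1: a local duality}
We realize $M$ as follows. Take two copies of each index, and a symmetric array $\mathsf A$ indexed by the copies. Its entries are uniform for distinct adjacent copies, zero otherwise, and independent up to symmetry. For each index, order the two copies at random. Label the first one as a row with probability $\rho$ and, independently, the second one as a column with probability $\rho$. Then $M$ is the submatrix of $\mathsf A$ selected by the labels $\omega$.

Exchanging the labels ``row'' and ``column'' on any set of edges preserves the law of $\omega$, conditionally on $\mathsf A$. Let $\omega^A$ be obtained by this exchange on $\Ed(A)$. Let $\rk(\omega)$ be the rank of the matrix formed by all the rows and by the columns in $\Ed(\Lambda)$, and set
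\[
\Delta_A=\frac{20}{K}\big(\rk(\omega)-\rk(\omega^A)\big).
\]
The configurations $\omega^A$ and $\omega^{A'}$ differ by the exchange on $\Ed(A)\triangle\Ed(A')$, which carries at most $2dK|A\triangle A'|$ indices. Condition on $\mathsf A$ and on the labels of all other indices. Then $\rk(\omega^A)-\rk(\omega^{A'})$ is centered, and it changes by at most $4$ when the labels of one index are modified. By the bounded differences inequality, the hypothesis of Theorem~\ref{th:FFS} holds with $\sigma^2=6400\,d/K$. So, for $K$ large, uniformly in $\Kb$ and $\Lambda$,
\begin{equation}\label{eq:fluct}
\Pb\big(\Delta_A\geq n\text{ for some $n$ and some }A\in\mathcal A_n\big)\leq1/200 .
\end{equation}

\subsubsection*{Step 2: unlikely events}
Fix $A\in\mathcal A_n$, and set $\varepsilon=1/(200d)$ and $m=\lceil\varepsilon n\rceil$. Let $I$ be the set of endpoints in $A$ of the edges of $\partial_eA$. Let $M_0$ be the submatrix of $M$ with rows and columns in $\Ed(A)$.

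We append to $M_0$ the rows in $\partial_eA$, restricted to the columns in $\Ed(A)$, one at a time in a fixed order. Each of these rows is attached to a site $v\in I$, and involves exactly the columns in $\Ed(A)$ whose edge contains $v$. A row is \emph{effective} if it increases the rank. It is \emph{accidental} if it is not effective although some vector of the current kernel touches $v$. We say that $A$ is \emph{bad} if one of the following occurs.
\begin{enumerate}
\item[(a)] At least $m$ edges of $\partial_eA$ carry fewer than $K/10$ rows.
\item[(b)] At least $m$ rows are accidental.
\item[(c)] There are distinct sites $v_1,\dots,v_m\in I$ and, for each $l$, a row $i_l$ and a column $j_l$ of $M_0$ on edges containing $v_l$, with two properties. The coordinates $j_1,\dots,j_m$ are linearly independent on $\ker M_0$, and no coordinate $i_l$ vanishes identically on $\ker M_0^T$.
\end{enumerate}
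By Hoeffding's inequality, (a) has probability at most $2^n\e^{-\kappa Km}$, where $\kappa>0$ is a numerical constant. Given the labels and the previous rows, a row is accidental with probability at most $1/|\Kb|$. So (b) has probability at most $2^{Kn}|\Kb|^{-m}$.

For (c), there are at most $(1+4d^2K^2)^n$ choices of sites, rows and columns. Fix one of them. Suppose that $M_0$ and $M_0'$ both satisfy (c) for this choice, and differ only in the entries $(i_l,j_l)$. Given $l$, take $x\in\ker M_0$ with $x_{j_l}=1$ and $x_{j_{l'}}=0$ for $l'\neq l$. Take $y\in\ker M_0'^T$ with $y_{i_l}=1$. Then
\[
0=y^T(M_0'-M_0)x=(M_0'-M_0)_{i_lj_l}.
\]
So, given the other entries, at most one value of these $m$ entries is possible. Hence (c) has probability at most $(1+4d^2K^2)^n|\Kb|^{-m}$.

Since $|\mathcal A_n|\leq C^n$, we can choose $K$ large, and then $|\Kb|$ large, so that
\begin{equation}\label{eq:bad}
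\Pb\big(A\text{ is bad for some $n$ and some }A\in\mathcal A_n\big)\leq1/200 .
\end{equation}

\subsubsection*{Step 3: the effect of the duality on a contour}
Let $S$ be the set of sites touched by $\Nc$, and assume that $0\in S$. Let $A$ be the connected component of the origin in $S$, with its holes filled. Then $A\subset\Lambda$, and $A\in\mathcal A_n$ for some $n$. We have $I\subset S$, whereas the outer endpoints of the edges of $\partial_eA$ are not in $S$.

It follows that each $x\in\Nc$ is a sum $x'+x''$, where $x'$ is supported in $\Ed(A)$ and $x''$ touches neither $A$ nor its neighbors. No row is adjacent to both supports, so $x'$ and $x''$ are codewords. We write accordingly $\Nc=\Nc'\oplus\Nc''$.

Let $a$ be the number of effective rows, and let $h$ be the number of columns in $\Ed(\Lambda)\setminus\Ed(A)$. The space $\Nc'$ is the kernel obtained once all the rows in $\partial_eA$ have been appended to $M_0$. By the rank--nullity theorem,
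\[
\rk(\omega)=h+\rk M_0+a-\dim\Nc'' .
\]
In the configuration $\omega^A$, the block $M_0$ is replaced by its transpose, and the elements of $\Nc''$ are still codewords. The vectors of $\ker M_0^T$ which do not touch $I$ are codewords too, since no row outside $\Ed(A)$ is adjacent to their support. If they form a subspace of codimension $b$ in $\ker M_0^T$, then
\[
\rk(\omega^A)\leq h+\rk M_0+b-\dim\Nc'' .
\]
Therefore $\rk(\omega)-\rk(\omega^A)\geq a-b$.

\subsubsection*{Step 4: proof of~\eqref{eq:peierls}}
Suppose that the set $A$ of Step~3 is not bad. Every site of $I$ is touched by $\Nc'$, which is contained in all the successive kernels. Each row in $\partial_eA$ is thus either effective or accidental. By the failure of (a) and (b),
\[
a\geq(1-\varepsilon)nK/10-\varepsilon n ,
\]
and all but at most $2\varepsilon n$ sites of $I$ have an effective row.

We claim that fewer than $m$ of the sites with an effective row are touched by $\ker M_0^T$. Otherwise, choose $m$ such sites and one effective row at each. These rows are linearly independent forms on $\ker M_0$, and each is a combination of the coordinates at its site. Expanding their exterior product, we find one coordinate at each site such that these $m$ coordinates are independent on $\ker M_0$. This is the event (c), which proves the claim.

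So $\ker M_0^T$ touches at most $3\varepsilon n$ sites of $I$, and $b\leq6dK\varepsilon n$. With our choice of $\varepsilon$ we obtain $a-b\geq Kn/20$, that is, $\Delta_A\geq n$. The estimates~\eqref{eq:fluct} and~\eqref{eq:bad} now give~\eqref{eq:peierls}.

\subsubsection*{Step 5: the case $c\geq\rho$}
Deleting other columns leaves a determined column determined, so $\phi$ is nonincreasing. It is enough to treat $c=\rho$. If $e_j=M^Ty$ with $y$ finitely supported, then $y$ touches an endpoint of the edge of $j$. Moreover $y$ is a codeword for the transpose of the matrix in which the column $j$ is deleted. This matrix is distributed as $M$ conditioned on $j$ not being a column. Since $M$ and $M^T$ have the same law, \eqref{eq:peierls} gives
\[
\phi(\rho)\leq\frac{2}{100(1-\rho)}\leq\frac1{10}.
\]

\subsubsection*{Step 6: the case $c<\rho$}
Let $\psi(c)$ be the probability that some codeword is nonzero at $j$, given that $j$ is a column. It is nondecreasing in $c$, and $\psi(\rho)\leq1/(100\rho)\leq1/10$ by~\eqref{eq:peierls}.

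Let $\Lambda$ be a cube of side $L$, and let $N$ be the number of indices in $\Ed(\Lambda)$. Set $n(c)=\E[\dim\Nc]$. Let $n'(c)$ be the expected dimension of the kernel when we keep the same columns, but only the rows whose adjacent indices all lie in $\Ed(\Lambda)$. Since $O(L^{d-1})$ nonzero rows are removed, $|n'(c)-n(c)|=O(L^{d-1})$ uniformly in $c$.

Adding a column $j$ increases the dimension of a kernel by one if the new kernel contains a vector which is nonzero at $j$, and leaves it unchanged otherwise. For the second matrix, the first case occurs whenever $j$ is not determined. Differentiating with respect to the probability of each column, we get
\[
\frac{dn}{dc}\leq N\psi(c),\qquad \frac{dn'}{dc}\geq N(1-\phi(c)).
\]
We integrate over $[c,\rho]$ and use the monotonicity of $\phi$ and $\psi$:
\[
(\rho-c)(1-\phi(c))\leq(\rho-c)\,\psi(\rho)+O(1/L).
\]
Letting $L\to+\infty$ gives $\phi(c)\geq9/10$, which concludes the proof of Lemma~\ref{lem:code}.

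\end{document}
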